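\documentclass[reqno]{amsart}

\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diver}{div}

\def\R{\mathbb R}
\def\Sp{\mathbb S}
\def\W{\mathcal W}
\def\calC{\mathcal C}
\def\calM{\mathcal M}
\def\calN{\mathcal N}
\def\calU{\mathcal U}
\def\calX{\mathcal X}
\def\ep{\varepsilon}
\def\la{\lambda}
\def\ka{\kappa}
\def\vp{\varphi}

\numberwithin{equation}{section}

\title[The Willmore flow below $8\pi$]
{On the Willmore flow below $8\pi$: finite-time singularities in every positive genus}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
The Willmore flow of a sphere, or of a torus of revolution, exists globally if the initial energy is less than $8\pi$. We show that this fails for general surfaces of any positive genus. For each $g\ge1$ there are embedded surfaces of genus $g$ in $\R^3$, with energy less than $8\pi$, whose handles collapse in finite time. For tori the energy can be arbitrarily close to the minimum $2\pi^2$, so that there is no energy threshold for global existence above the minimum. The proof rests on weighted $L_2$-estimates which are uniform along the non-compact M\"obius orbit of a Lawson surface.
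\end{abstract}

\maketitle

\section{Introduction}

\noindent
Maximal regularity provides a satisfactory local theory for geometric evolution equations of fourth order, and it reduces global existence to a priori bounds. Time weights allow these bounds to be rather weak. LeCrone, Pr\"uss and Wilke \cite{LPW}, building on \cite{KPW}, prove that a graph moving by the Willmore flow exists globally if it stays bounded in a suitable Besov space embedded in $C^1$; see \cite{LSS} for closed surfaces. This theory does not say where such bounds should come from. For the Willmore flow
\begin{equation}\label{flow}
V=-\Delta_\Gamma H-|A^\circ|^2H
\end{equation}
of closed surfaces $\Gamma(t)\subset\R^3$ the natural source is the energy
$$\W(\Gamma)=\frac14\int_\Gamma H^2,$$
which decreases along solutions. Here $V$ is the velocity in the direction of the outer normal $\nu$, $H=-\diver_\Gamma\nu$, and $A^\circ$ is the trace-free second fundamental form. One therefore wants to know which bound on $\W(\Gamma_0)$ guarantees global existence.

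For spheres the answer is a theorem of Kuwert and Sch\"atzle \cite{KS04}, preceded by \cite{Sim01,KS01,KS02}: if $\W(\Gamma_0)\le8\pi$, the flow exists globally and converges to a round sphere. Dall'Acqua, M\"uller, Sch\"atzle and Spener \cite{DMSS} proved the corresponding result, with the same constant, for tori of revolution. Above $8\pi$ convergence can fail \cite{Bla09,DMSS}, as was suggested by the computations in \cite{MS02}. Recently Rupp and Schlierf obtained blow-up in finite time for figure-eight tori of revolution; see the account in \cite[Section 1.1]{Whe26}. These tori intersect themselves, so their energy is at least $8\pi$ by the Li--Yau inequality \cite{LY}.

There remains the question whether the $8\pi$-theorem extends to all tori and to higher genus, or whether at least an energy close to the minimum suffices. The static theory points in this direction. The minimal energy of tori is $2\pi^2$, and it is attained only by M\"obius images of the Clifford torus \cite{MN}. There is a gap to the next critical value \cite{MoNg}. Moreover, the flow converges if it starts close enough, in a strong norm, to a given local minimizer \cite{CFS}.

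We show that the answer is negative in every positive genus. Let $\xi_{g,1}\subset\Sp^3$ denote the Lawson minimal surface of genus $g$. Its area satisfies $|\xi_{g,1}|<8\pi$, and $|\xi_{1,1}|=2\pi^2$. Our main result, Theorem \ref{main}, contains the following statement.

\medskip

\noindent
{\em For every $g\ge1$ and every $\delta>0$ there is a smooth embedded surface $\Gamma_0\subset\R^3$ of genus $g$ with $\W(\Gamma_0)<|\xi_{g,1}|+\delta$ whose Willmore flow becomes singular in finite time. The surfaces remain embedded and close to the unit sphere, while all their handles collapse.}

\medskip

\noindent
We know of no earlier example of a closed surface with energy below $8\pi$ whose flow is singular, in finite or in infinite time.

The mechanism is as follows. All M\"obius images of $\xi_{g,1}$ are equilibria of \eqref{flow}. Project $\xi_{g,1}$ stereographically from a pole at a small distance $\la$ from a non-umbilical point. After a similarity the result looks like the unit sphere with handles of size $\la$ at the north pole. Away from the handles its height over the sphere is, to first order, a positive multiple of $\la G$, where
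\begin{equation}\label{defG}
G(X)=(1+X_3)\,\frac{X_1^2-X_2^2}{X_1^2+X_2^2}.
\end{equation}
The function $G$ does not belong to the energy space $H^2(\Sp^2)$, but it does belong to $L_2(\Sp^2)$. Hence in the $L_2$-metric, for which \eqref{flow} is a gradient flow, this curve of equilibria ends at $\la=0$ after a finite length. We prove that nearby solutions move almost perpendicularly to the curve. They therefore almost conserve the moment
\begin{equation}\label{defI}
I(\Gamma)=\int_{\Omega(\Gamma)}G\,dX,
\end{equation}
where $\Omega(\Gamma)$ is the enclosed region. The equilibria with small $\la$ have $I>0$, whereas a small deformation of the large sphere makes $I$ negative. A solution with such an initial value heads for an equilibrium with $\la<0$, and there is none. Two reflection symmetries keep the handles from turning or sliding away.

The main work is to obtain estimates which are uniform as $\la\to0$, without any relation between $\la$ and the size of the deformation. For this we use a spatial weight. The interaction between an inverted surface and the trace-free curvature of the surface to which it is attached goes back to the connected sum construction of Bauer and Kuwert \cite{BK}. Degenerating M\"obius images of the Clifford torus were analysed, for a stationary problem, by Ikoma, Malchiodi and Mondino \cite{IMM}.

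We first work with a general minimal surface $\Sigma\subset\Sp^3$ subject to three hypotheses. Section \ref{sec:min} shows that $\Sigma$ minimizes $\W$ among symmetric surfaces in a weak neighbourhood. Section \ref{sec:est} contains the uniform estimates, and Section \ref{sec:collapse} the proof of collapse. In Section \ref{sec:appl} we verify the hypotheses for the Clifford torus and for the Lawson surfaces.

\medskip

\noindent
\textbf{Notations.} Unless stated otherwise, surfaces are smooth, closed, connected and embedded in $\R^3$ or in $\Sp^3\subset\R^4$. We write $|S|$ for the area and $A$ for the second fundamental form \emph{in the surrounding Euclidean space}. For $S\subset\Sp^3$ the symbols $H$ and $A^\circ$ refer to $\Sp^3$, and $\W(S)=\int_S(1+H^2/4)$ is the Willmore energy of $S$ in $\R^4$. In both cases we set
$$E_S=\Delta_SH+|A^\circ|^2H.$$
A variation with normal speed $\vp$ changes $\W$ at the rate $\frac12\int_SE_S\vp$. A M\"obius map with length factor $\sigma$ preserves $\W$, hence it multiplies $E$ by $\sigma^{-3}$. The distance
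$$d(S,S')=\sup\Big\{\Big|\int_S\vp-\int_{S'}\vp\Big|:\ |\vp|\le1,\ \operatorname{Lip}\vp\le1\Big\}$$
metrizes weak convergence of area measures on bounded sets. A set or a function is \emph{symmetric} if it is invariant under both reflections $x_1\mapsto-x_1$ and $x_2\mapsto-x_2$. A map is \emph{equivariant} if it commutes with them. We denote $L_2$-norms by $\|\cdot\|$, and we use the pointwise abbreviations $|v|_1=|v|+|\nabla v|$ and $|v|_2=|v|_1+|\nabla^2v|$. Finally, $a\simeq b$ means $ca\le b\le Ca$.

\section{Local minimality in a weak topology}\label{sec:min}

We use the following known facts, in which $\ep_0,c_0>0$ are universal constants.

\begin{itemize}
\item[(K1)] Each surface $\Gamma_0\subset\R^3$ generates a unique smooth solution of \eqref{flow}, as a family of immersions, on a maximal interval $[0,t^+)$. It inherits the symmetries of $\Gamma_0$, and $\frac{d}{dt}\W=-\frac12\|V\|^2$; see \cite{Sim01,KS02}. Immersions with $\W<8\pi$ are embeddings \cite{LY}.

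\item[(K2)] Let $\W(S)\le8\pi$ and $x\in S$. Then $|S\cap B_s(x)|\le Cs^2$ for all $s$, and $|S\cap B_s(x)|\ge cs^2$ for $s\le\diam S$. For $s\le\rho$ and $\delta>0$,
$$s^{-2}|S\cap B_s(x)|\le(1+\delta)\rho^{-2}|S\cap B_\rho(x)|+C_\delta\int_{S\cap B_\rho(x)}|A|^2.$$
These are consequences of Simon's monotonicity formula; see \cite[Section 1]{Si93} and \cite[Appendix A]{KS04}.

\item[(K3)] Let $S$ be properly immersed in a neighbourhood of $\bar B$, where $B=B_\rho(x)$ and $x\in S$. If $\int_{S\cap B}|A|^2\le\ep_0$, then by \cite[Theorem 2.10]{KS01}
$$|A(x)|^2\le C\big(\|E_S\|_{L_2(S\cap B)}+\rho^{-2}\|A\|_{L_2(S\cap B)}\big)\|A\|_{L_2(S\cap B)}.$$

\item[(K4)] If $\int_{\Gamma_0\cap B_\rho(x)}|A|^2\le\ep\le\ep_0$ for all $x\in\R^3$, then $t^+>c_0\rho^4$ and
$$|\nabla^kA|\le C_k\sqrt\ep\;t^{-(k+1)/4}\quad\text{on }\Gamma(t),\quad 0<t\le c_0\rho^4,\ k\ge0;$$
see \cite[Theorem 1.2]{KS02} and \cite[Theorem 3.5]{KS01}.
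\end{itemize}

Testing with $(s-|\cdot-x|)_+$ and using the lower bound in (K2), we obtain
\begin{equation}\label{haus}
\min\{1,\dist(x,S')\}^3\le C\,d(S,S'),\quad x\in S,
\end{equation}
where $C$ depends only on a lower bound for $\diam S$. Along the flow we have $\frac{d}{dt}\int_{\Gamma(t)}\vp=\int_{\Gamma(t)}(\partial_\nu\vp-H\vp)V$. So if the area stays bounded and $\W\le8\pi$, then
\begin{equation}\label{move}
d(\Gamma(t_1),\Gamma(t_2))\le C\int_{t_1}^{t_2}\|V\|\,dt.
\end{equation}

Let $\calC=\{x\in\Sp^3:x_1=x_2=0\}$. The orientation preserving M\"obius maps of this circle extend, through $SO^+(2,1)\subset SO^+(4,1)$, to a connected group $\calM$ of equivariant M\"obius maps of $\Sp^3$. It acts simply transitively on the triples of distinct points of $\calC$ with a given cyclic order.

Let $\Sigma\subset\Sp^3$ be a symmetric minimal surface of genus $g$ with unit normal $n=(n_1,\dots,n_4)$. In our notation its Jacobi operator is $J=-\Delta_\Sigma-|A|^2$, and $Jn_i=-2n_i$. The surface $\Sigma$ is a critical point of $\W$, with second variation
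$$B(v,\vp)=\frac12\int_\Sigma Jv\,(J+2)\vp;$$
see Weiner \cite{Wei}. In Sections \ref{sec:min}--\ref{sec:collapse} we make the following assumptions.
{\em
\begin{itemize}
\item[(H1)] $|\Sigma|<8\pi$, and $\Sigma$ meets $\calC$ orthogonally at three distinct points $q_0,q_1,q_2$.
\item[(H2)] The point $q_0$ is not umbilical.
\item[(H3)] $B(v,v)\ge0$ for all symmetric $v\in H^2(\Sigma)$. If equality holds and $v$ vanishes at $q_0,q_1,q_2$, then $v=0$.
\end{itemize}}
\noindent
Constants may depend on $\Sigma$. We choose coordinates with $q_0=e_4$ and $n(q_0)=e_3$, and we put
$$r(x)=|x-q_0|,\qquad \psi(y)=y_1^2-y_2^2\quad(y\in\R^2).$$
By symmetry and minimality, on $\Sigma$ near $q_0$ we have
\begin{equation}\label{taylor}
x_3=b\,\psi(x_1,x_2)+O(r^4),\qquad n_4=b\,\psi(x_1,x_2)+O(r^4).
\end{equation}
The second formula follows from the first and $n\cdot x=0$. By (H2), $b\ne0$. Interchanging $x_1$ and $x_2$ if necessary, we assume $b>0$.

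For $v$ small in $C^1(\Sigma)$ let $\Sigma_v=\{x\cos v(x)+n(x)\sin v(x):x\in\Sigma\}$. This graph is symmetric if and only if $v$ is. Its energy is the integral of a smooth function of $(x,v,\nabla v,\nabla^2v)$ which is a polynomial of degree two in $\nabla^2v$. Write $\W'(v)\vp=\frac{d}{ds}\W(\Sigma_{v+s\vp})|_{s=0}$. Taylor's formula then gives
\begin{equation}\label{rem}
|\W'(v)\vp-B(v,\vp)|\le C\int_\Sigma\big(|v|_1|v|_2|\vp|_2+|v|_2^2|\vp|_1\big),
\end{equation}
with no smallness condition on $\nabla^2v$.

Let $\calX$ be the space of symmetric $v\in H^2(\Sigma)$ which vanish at $q_0,q_1,q_2$, and let $e(S)=\W(S)-|\Sigma|$. By (H3), ellipticity and the embedding $H^2\hookrightarrow C^0$, the form $B$ is coercive on $\calX$. Applying \eqref{rem} to $(sv,v)$ and integrating over $s\in[0,1]$, we conclude that
\begin{equation}\label{coerc}
e(\Sigma_v)\simeq B(v,v)\simeq\|v\|_{H^2}^2\quad\text{for $v\in\calX$ small in $C^1$}.
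\end{equation}

The solutions to be studied are not known to be graphs over $\Sigma$ at all times, so we need a larger neighbourhood. For $0<\ka<8\pi-|\Sigma|$ let $\calN_\ka$ be the set of symmetric surfaces $S\subset\Sp^3$ of genus $g$ with
$$q_0,q_1,q_2\in S,\qquad d(S,\Sigma)\le\ka,\qquad e(S)\le\ka.$$

\begin{lem}\label{flat}
For each $\eta>0$ there are $\ka,\rho>0$ such that every $S\in\calN_\ka$ satisfies
\begin{equation}\label{flateq}
\int_{S\cap B_\rho(x)}|A|^2\le\eta\quad(x\in\R^4),\qquad\dist(x,\Sigma)\le\eta\,r(x)\quad(x\in S).
\end{equation}
\end{lem}

\begin{proof}
Let $S_j\in\calN_{\ka_j}$ with $\ka_j\to0$. By \eqref{haus}, $S_j\to\Sigma$ in Hausdorff distance. By Allard's compactness theorem \cite{All} the convergence also holds in the sense of varifolds. The integral of $|A|^2$ over an open set is lower semicontinuous under this convergence \cite{Hut}. On the other hand, the Gauss--Bonnet theorem gives
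$$\int_{S_j}|A|^2=\int_\Sigma|A|^2+4e(S_j).$$
Hence the measures $|A|^2dS_j$ converge weakly to $|A|^2d\Sigma$, which proves the first inequality.

For the second one put
$$\beta_j(s)=s^{-1}\max\{|x_3|:x\in S_j,\ r(x)\le s\}.$$
Let $s_j\to0$. By (K2) and the first part, a subsequence of $(S_j-q_0)/s_j$ converges, as varifolds and locally in Hausdorff distance, to a stationary integral varifold in $T_{q_0}\Sp^3=\R^3$. Its support contains $0$, and its mass in each ball $B_s(0)$ is at most $\pi s^2$. It is therefore a plane. Being symmetric, it is a coordinate plane. Thus the only possible limit points of $\beta_j(s_j)$ are $0$ and $1$.

Consequently there is $s_0>0$ such that, for large $j$, we have $\beta_j(s)\notin[\frac14,\frac34]$ for all $s\le s_0$. By \eqref{taylor} and Hausdorff convergence we may also assume $\beta_j(s_0)<\frac14$. Since $\beta_j(s')\le2\beta_j(s)$ for $s/2\le s'\le s$, induction over dyadic intervals yields $\beta_j<\frac14$ on $(0,s_0]$. Hence $\beta_j(s_j)\to0$ whenever $s_j\to0$. Near $q_0$ we have $\dist(x,\Sigma)\le C(|x_3|+r^2)$, and away from $q_0$ we use Hausdorff convergence. This proves the second inequality.
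\end{proof}

\begin{lem}\label{graph}
Let $\rho:S\to(0,3]$ be $1$-Lipschitz on a surface $S\subset\Sp^3$, and suppose that
$$\dist(\cdot,\Sigma)\le\eta\rho,\qquad|A|\le K/\rho,\qquad\big||S|-|\Sigma|\big|\le\eta.$$
If $\eta$ is small, depending on $K$, then $S=\Sigma_v$ with $\|v\|_{C^1}\le C_K\sqrt\eta$. With $\rho=r$, the same holds over $\Sigma\setminus\{q_0\}$ for a possibly disconnected surface which is properly immersed in $\Sp^3\setminus\{q_0\}$.
\end{lem}

\begin{proof}
Consider the signed distance from $\Sigma$ along a geodesic of $S$ which starts at $x$ and has length $\sqrt\eta\,\rho(x)$. It is bounded by $C\eta\rho(x)$, and its second derivative by $C_K/\rho(x)$. So its derivative at $x$ is at most $C_K\sqrt\eta$. The nearest point projection onto $\Sigma$, or onto $\Sigma\setminus\{q_0\}$, is thus a proper local diffeomorphism with Jacobian close to one. It is a covering, and the condition on the area leaves room for exactly one sheet.
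\end{proof}

We can now extend \eqref{coerc} to $\calN_\ka$, at the cost of a worse exponent. The proof uses an auxiliary Willmore flow for smoothing. Stability estimates for spheres were derived from the flow in \cite{KuSc}.

\begin{thm}\label{rigid}
There are $\ka,C>0$ such that $d(S,\Sigma)^6\le Ce(S)$ for all $S\in\calN_\ka$. In particular $e\ge0$ on $\calN_\ka$.
\end{thm}

\begin{proof}
It suffices to take an arbitrary sequence $S_j\in\calN_{\ka_j}$ with $\ka_j\to0$ and to prove the inequality for large $j$. Put $e_j=e(S_j)$. Fix an equivariant stereographic projection $\Psi$ with pole in $\calC\setminus\Sigma$. Choose $\rho_j\to0$ so slowly that $S_j$ lies within $o(\rho_j)$ of $\Sigma$. By Lemma \ref{flat}, (K4) applies to $\Psi(S_j)$ with radius $\rho_j$ and with $\ep=\ep_j\to0$.

Run the flow from $\Psi(S_j)$ up to the time $c_0\rho_j^4$, and let $S_j'\subset\Sp^3$ be the preimage of the result. Since $|V|\le C\sqrt{\ep_j}\,t^{-3/4}$, the surface $S_j'$ still lies within $o(\rho_j)$ of $\Sigma$. It satisfies $|A|\le C/\rho_j$, and by \eqref{move}
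\begin{equation}\label{aux}
d(S_j,S_j')\le C\rho_j^2\,\big(\W(S_j)-\W(S_j')\big)^{1/2}.
\end{equation}
By Lemma \ref{graph}, $S_j'$ is a symmetric graph which tends to $\Sigma$ in $C^1$. Its points over $q_0,q_1,q_2$ lie on $\calC$. Let $M_j\in\calM$ map them to $q_0,q_1,q_2$. Then $M_j\to\mathrm{id}$, and $M_jS_j'=\Sigma_{v_j}$ with $v_j\in\calX$ tending to zero in $C^1$. Now \eqref{coerc} gives
$$c\|v_j\|_{H^2}^2\le e(S_j')\le e_j.$$
Hence $0\le\W(S_j)-\W(S_j')\le e_j$, and \eqref{aux} yields $d(M_jS_j,\Sigma)\le C\sqrt{e_j}$.

By \eqref{haus}, the points $M_jq_i\in M_jS_j$ are within $Ce_j^{1/6}$ of $\Sigma$. They lie on $\calC$ near $q_i$, and $\calC$ is transversal to $\Sigma$ there. Thus $|M_jq_i-q_i|\le Ce_j^{1/6}$ for $i=0,1,2$, so $M_j$ is within $Ce_j^{1/6}$ of the identity in $C^1$. It follows that $d(S_j,\Sigma)\le Ce_j^{1/6}$.
\end{proof}

\section{Estimates in weighted $L_2$-spaces}\label{sec:est}

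We now transfer the surfaces of $\calN_\ka$ to $\R^3$ by strongly distorting M\"obius maps. Let $p_\la=e_3\sin\la+e_4\cos\la$, and let
$$\pi_\la(x)=\frac{(x_1,\;x_2,\;x_3\cos\la-x_4\sin\la)}{1-x\cdot p_\la}$$
be the stereographic projection from $p_\la$. For small $\la>0$, $R>0$ and $h\in\R$ define
$$\Phi_\la=\sin\la\;\pi_\la+e_3\cos\la,\qquad\Phi_{\la,R,h}=R\,\Phi_\la+he_3.$$
The length factor $\sigma$ of $\Phi_\la$ satisfies
\begin{equation}\label{sigma}
\sigma(x)=\frac{\sin\la}{1-x\cdot p_\la}=\frac{2\sin\la}{|x-p_\la|^2},\qquad|\Phi_\la(x)|^2=1+2\sigma(x)x_3.
\end{equation}
So $\Phi_\la$ maps $\{x_3<0\}$ onto the unit ball. Moreover, $\Phi_\la(q_0)=-e_3$, while $\Phi_\la(x)\to e_3$ as $\la\to0$ for each $x\ne q_0$.

Let $\calU_\ka$ be the set of surfaces $\Gamma=\Phi(S)$, $\Phi=\Phi_{\la,R,h}$, with
\begin{equation}\label{defU}
S\in\calN_\ka,\qquad0<\la\le\ka,\qquad|R-1|\le\ka,\qquad|h|\le\ka.
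\end{equation}
The representation is regarded as part of the data, and we write $e(\Gamma)=e(S)$. In this section $o(1)$ denotes quantities which tend to zero, uniformly, as $\ka\to0$.

By \eqref{taylor} and Lemma \ref{flat} we have $|x_3|\le o(1)r+Cr^2$ on $S$. Therefore $|x-p_\la|\simeq\la+r$, and
\begin{equation}\label{sigma2}
\sigma\simeq\frac{\la}{(\la+r)^2}\quad\text{on }S.
\end{equation}
The same holds on every graph $\Sigma_v$ with $v(q_0)=0$ and $v$ small in $C^1$. By \eqref{sigma}, $\Gamma$ lies within $o(1)$ of the unit sphere. In particular $|\Gamma|\le C$ by (K2).

We also record a limit. Suppose that $x\in\Sp^3$ satisfies $(x_1,x_2)=\la y$, $x_3=o(\la)$ and $x_4>0$, and that $(\la,R,h)\to(0,1,0)$. Then, locally uniformly in $y\ne0$,
\begin{equation}\label{limit}
\la\sigma(x)\to\frac{2}{1+|y|^2},\quad\Phi(x)\to\frac{(2y,|y|^2-1)}{1+|y|^2},\quad G(\Phi(x))\to\frac{2\psi(y)}{1+|y|^2}.
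\end{equation}

\begin{lem}\label{good}
If $\ka$ is small, $\Gamma\in\calU_\ka$ and $\|E_\Gamma\|\le\ka$, then $S=\Sigma_v$ with $v\in\calX$ and
\begin{equation}\label{small}
\sup_\Sigma\big(|v|_1+r|v|_2\big)=o(1).
\end{equation}
\end{lem}

\begin{proof}
Put $\rho=\la+r$. By Lemma \ref{flat} we can fix $\theta\in(0,\frac12)$ such that (K3) applies to $S\subset\R^4$ in every ball $B=B_{\theta\rho(x)}(x)$, $x\in S$. On $S\cap B$ we have $\sigma\le C/\rho(x)$. Since $\|E_\Gamma\|^2=R^{-4}\int_S\sigma^{-4}E_S^2$, we obtain
$$\rho(x)^2|A(x)|^2\le C\big(\|E_\Gamma\|+\|A\|_{L_2(S\cap B)}\big)\|A\|_{L_2(S\cap B)}.$$
Thus $\rho|A|\le C$. Lemmas \ref{flat} and \ref{graph} show that $S=\Sigma_v$ with $\|v\|_{C^1}=o(1)$. Clearly $v\in\calX$ and $|v|_2\le C(1+|A|)$.

The displayed inequality and Lemma \ref{flat} also show that $r|v|_2$ is as small as we wish on $\{r\le s\}$, provided first $s$ and then $\ka$ is chosen small. On $\{r\ge s/2\}$ the function $v$ is bounded in $C^2$, and $\Delta_SH=E_S-|A^\circ|^2H$ is bounded in $L_2$. Interior elliptic estimates bound $H$ in $C^\alpha$, and then $v$ in $C^{2,\alpha}$, on $\{r\ge s\}$. Interpolation with the $C^1$-norm gives $|v|_2=o(1)$ there.
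\end{proof}

The relevant weighted norms on $\Sigma$ are
$$\|v\|_+=\big\|r^{1/2}|v|_2\big\|,\qquad\|\vp\|_-=\big\|r^{-1/2}|\vp|_2\big\|.$$
For smooth $v$, and for smooth symmetric $\vp$ with $\vp(q_0)=0$, we have
\begin{align}
\big\|r^{-1/2}|v|_1\big\|&\le C\|v\|_+,\label{H1}\\
\|r^{-5/2}\vp\|+\|r^{-3/2}\nabla\vp\|&\le C\|\vp\|_-,\label{H2}\\
\|r^{-2}\vp\|+\|r^{-1}\nabla\vp\|&\le C\|\vp\|_{H^2}.\label{H3}
\end{align}
To see this, localize in the coordinates $(x_1,x_2)$ and use Hardy's inequality $\||y|^{s-1}f\|\le|s|^{-1}\||y|^s\nabla f\|$ in $\R^2$. It holds for $s\ne0$ whenever the left side is finite. Finiteness is guaranteed here, since $\vp$ is even and so $\vp=O(r^2)$. The case $s=0$ is needed only for the odd function $f=\nabla\vp$, for which it follows from Wirtinger's inequality on circles. By density, \eqref{H3} holds for all $\vp\in\calX$.

\begin{lem}\label{linear}
Every smooth $v\in\calX$ satisfies
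$$\|v\|_+\le C\sup\big\{B(v,\vp):\ \vp\text{ smooth and symmetric},\ \vp(q_0)=0,\ \|\vp\|_-\le1\big\}.$$
\end{lem}

\begin{proof}
Call the supremum $m$. Then $|B(v,\vp)|\le Cm\|\vp\|_-$ for \emph{all} smooth $\vp$. Indeed, $B(v,\vp)$ is unchanged if we first average $\vp$ over the reflections and then subtract $\vp(q_0)n_3$. Here we use $(J+2)n_3=0$, $n_3(q_0)=1$ and $|\vp(q_0)|\le C\|\vp\|_-$.

Let $\Pi$ be the orthogonal projection onto the kernel of $L=\frac12J(J+2)$. The operator $T=L^{-1}(1-\Pi)$ is pseudodifferential of order $-4$. Operators of order zero are bounded on $L_2(\Sigma,r^{-1}dx)$, because $r^{-1}$ is an $A_2$-weight in dimension two \cite{Mil}. So if $D$ is a differential operator of order at most two and $f$ is smooth, then
$$\Big|\int_\Sigma f\,D(v-\Pi v)\Big|=|B(v,TD^*f)|\le Cm\|TD^*f\|_-\le Cm\|r^{-1/2}f\|.$$
By duality, $\|v-\Pi v\|_+\le Cm$.

By H\"older's inequality, $\|\cdot\|_+$ controls the norm of $W^2_p$ for $1<p<4/3$, and hence the supremum norm. Since $v(q_i)=0$, we get $|\Pi v(q_i)|\le Cm$ for $i=0,1,2$. The function $\Pi v$ is a symmetric element of the finite dimensional kernel, so (H3) gives $\|\Pi v\|_+\le Cm$.
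\end{proof}

The next theorem is the core of the paper. Its constants do not depend on $\la$.

\begin{thm}\label{key}
There is $C>0$ with the following property. For each $\eta>0$ there is $\ka>0$ such that every $\Gamma\in\calU_\ka$ with $\|E_\Gamma\|\le\ka$ satisfies
\begin{align}
e(\Gamma)&\le C\|E_\Gamma\|^2,\label{keya}\\
\Big|\int_\Gamma G\,E_\Gamma\Big|&\le\eta\|E_\Gamma\|,\label{keyb}\\
I(\Gamma)&\ge-C\|E_\Gamma\|.\label{keyc}
\end{align}
\end{thm}

\begin{proof}
Put $\ep=\|E_\Gamma\|$ and write $S=\Sigma_v$ as in Lemma \ref{good}. We identify functions on $\Sigma$, $S$ and $\Gamma$. Let $\omega=1+o(1)$ be the cosine of the angle between the normal of $S$ and the normal geodesics of $\Sigma$. The pole $p_\la$ lies on the side to which $n$ points, so this side corresponds to the exterior of $\Gamma$. The variation $v+s\vp$ moves $\Gamma$ with outward speed $R\sigma\omega\vp$. Hence
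\begin{equation}\label{firstvar}
\W'(v)\vp=\frac R2\int_\Gamma E_\Gamma\,\sigma\omega\vp,\qquad|\W'(v)\vp|\le C\ep\|\sigma^2\vp\|_{L_2(\Sigma)}.
\end{equation}

We first take $\vp=v$. By \eqref{sigma2}, $\sigma^2\le Cr^{-2}$. Combining \eqref{coerc}, \eqref{rem}, \eqref{firstvar} and \eqref{H3}, we find
$$c\|v\|_{H^2}^2\le C\ep\|v\|_{H^2}+o(1)\|v\|_{H^2}^2.$$
Thus
\begin{equation}\label{vH2}
\|v\|_{H^2}\le C\ep,
\end{equation}
and \eqref{keya} follows from \eqref{coerc}.

Next, let $\vp$ be admissible in Lemma \ref{linear}. By \eqref{sigma2} we also have $\sigma^2\le C\sqrt\la\,r^{-5/2}$. So \eqref{firstvar} and \eqref{H2} give $|\W'(v)\vp|\le C\ep\sqrt\la$. By \eqref{small} and \eqref{H2}, the right side of \eqref{rem} is at most
$$o(1)\int_\Sigma|v|_2\big(|\vp|_2+r^{-1}|\vp|_1\big)\le o(1)\|v\|_+.$$
Lemma \ref{linear} now yields
\begin{equation}\label{vplus}
\|v\|_+\le C\ep\sqrt\la.
\end{equation}

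To prove \eqref{keyb} we take $\vp=n_4$. We have $B(v,n_4)=0$, and $|n_4|_1\le Cr$ by \eqref{taylor}. Therefore \eqref{rem}, \eqref{H1} and \eqref{vplus} give
$$|\W'(v)n_4|\le C\int_\Sigma\big(|v|_1|v|_2+r|v|_2^2\big)\le C\|v\|_+^2\le C\ep^2\la.$$
The factor $\la$ is exactly what is needed. With $G_*=\sigma\omega n_4/(b\la)$, formula \eqref{firstvar} turns the last estimate into
$$\Big|\int_\Gamma G_*E_\Gamma\Big|\le C\ep^2.$$
By \eqref{taylor} and \eqref{sigma2}, $G_*$ is uniformly bounded on $\Gamma$, and so is $G$. Fix $K>1$. By \eqref{sigma2}, the part of $\Gamma$ on which $r/\la\notin[K^{-1},K]$ has area at most $CK^{-2}$. On the remaining part, $G_*-G=o(1)$ by \eqref{taylor} and \eqref{limit}. As $K$ is arbitrary, $\|G_*-G\|_{L_2(\Gamma)}=o(1)$. Hence the left side of \eqref{keyb} is at most $(C\ep+o(1))\ep$, which proves \eqref{keyb}.

For \eqref{keyc} we first treat the equilibrium $\Phi(\Sigma)$. Let $U$ be the component of $\Sp^3\setminus\Sigma$ which does not contain $p_\la$. The integral of $G$ over the ball $\Phi(\{x_3<0\})$ vanishes, so
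$$I(\Phi(\Sigma))=R^3\int_{\Sp^3}\big(\mathbf 1_U-\mathbf 1_{\{x_3<0\}}\big)\,(G\circ\Phi)\,\sigma^3.$$
The complement of a fixed small neighbourhood of $q_0$ contributes $O(\la^3)$. Inside this neighbourhood we integrate, with sign, from $x_3=0$ to $x_3=b\psi+O(r^4)$. We substitute $(x_1,x_2)=\la y$ and divide by $\la$. The integrand is then dominated by $C|y|^2(1+|y|^2)^{-3}$, and \eqref{limit} gives
\begin{equation}\label{Ieq}
I(\Phi(\Sigma))=\la\Big(16b\int_{\R^2}\frac{\psi(y)^2}{(1+|y|^2)^4}\,dy+o(1)\Big)>0.
\end{equation}
Now let $\omega_s$ be the cosine belonging to $\Sigma_{sv}$. Then
\begin{equation}\label{Idiff}
I(\Phi(\Sigma_v))-I(\Phi(\Sigma))=R^3\int_0^1\int_{\Sigma_{sv}}(G\circ\Phi)\,\sigma^3\omega_s\,v\;ds.
\end{equation}
By \eqref{sigma2}, $\|r^2\sigma^3\|\le C$. So \eqref{H3} and \eqref{vH2} bound the right side by $C\|r^{-2}v\|\le C\ep$. Together with \eqref{Ieq} this proves \eqref{keyc}.
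\end{proof}

\section{Collapse of the handles}\label{sec:collapse}

Let $\Gamma_0=\Phi^0(S_0)\in\calU_\ka$, and let $f(t,\cdot):S_0\to\R^3$, $0\le t<t^+$, be the normal parametrization of its flow. By (K1) these maps are equivariant embeddings. The three points $f(t,q_i)$ therefore stay on the $X_3$-axis and keep their order. Hence there is a unique continuous path $M(t)\in\calM$, with $M(0)=\mathrm{id}$, such that $\Phi^t=\Phi^0\circ M(t)$ maps $q_i$ to $f(t,q_i)$ for $i=0,1,2$. We put
$$S(t)=(\Phi^t)^{-1}(\Gamma(t)).$$
This surface is symmetric and contains $q_0,q_1,q_2$.

Write the pole of $\Phi^t$ as $p_{\la(t)}$, with $\la$ continuous. Since $\Phi^t(q_0)\ne\infty$, we have $\la(t)>0$. Two M\"obius maps with the same pole differ by a similarity. So by equivariance and continuity, $\Phi^t=\Phi_{\la(t),R(t),h(t)}$ with continuous $R$ and $h$, as long as $\la(t)$ is small. We always use this representation of $\Gamma(t)$.

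\begin{thm}\label{collapse}
Assume {\rm(H1)--(H3)}, and let $\vartheta,\ka_1>0$. Then there is $\ka>0$ with the following property. If $\Gamma_0\in\calU_\ka$ and
\begin{equation}\label{crit}
I(\Gamma_0)<-\vartheta\sqrt{e(\Gamma_0)},
\end{equation}
then $t^+<\infty$. Moreover, $\Gamma(t)\in\calU_{\ka_1}$ for all $t<t^+$, and
$$\la(t)\to0,\qquad d(S(t),\Sigma)\to0\qquad\text{as }t\to t^+.$$
\end{thm}

\begin{proof}
Fix $\ka_*>0$ for which Theorem \ref{rigid} holds, as well as Theorem \ref{key} with $\eta=1$. After enlarging the constant, \eqref{keya} is valid on all of $\calU_{\ka_*}$, since $e\le\ka_*$ covers the case $\|E_\Gamma\|>\ka_*$. We may decrease $\ka_1$ whenever necessary, and we assume $\ka_1\le\ka_*$. Write $e(t)=e(\Gamma(t))$ and $e_0=e(0)$.

\emph{Step 1: the solution stays in $\calU_{\ka_1}$.} Suppose that $\Gamma(t)\in\calU_{\ka_1}$ on $[0,t_1]$. Then $0\le e\le e_0$ there. As long as $e>0$,
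$$-\frac{d}{dt}\sqrt e=\frac{\|V\|^2}{4\sqrt e}\ge c\|V\|,$$
and once $e=0$ the solution is stationary. Therefore
\begin{equation}\label{length}
\int_0^{t_1}\|V\|\,dt\le C_1\sqrt{e_0},\qquad\int_0^{t_1}\|V\|^2dt\le2e_0,
\end{equation}
where $C_1$ is independent of $\ka_1$ and $t_1$.

Assume that for some sequence $\ka\to0$ there are solutions starting in $\calU_\ka$, and first times $t_1$ at which one of the numbers $d(S,\Sigma)$, $\la$, $|R-1|$, $|h|$ reaches $\ka_1$. By Theorem \ref{rigid}, $d(S(t_1),\Sigma)\to0$. The surfaces $\Gamma_0$ lie within $o(1)$ of the unit sphere. By \eqref{length}, \eqref{move} and \eqref{haus}, so do the surfaces $\Gamma(t_1)$. Here the diameter of $\Gamma(t_1)$ is bounded below, since it contains $\Phi^{t_1}(q_0)$ and $\Phi^{t_1}(q_1)$.

Let $(\bar\la,\bar R,\bar h)$ be a limit point of the parameters at time $t_1$. If $\bar\la>0$, then $\Phi_{\bar\la,\bar R,\bar h}(\Sigma)$ is contained in the unit sphere, which contradicts (H2). So $\bar\la=0$. Then $\Phi^{t_1}(q_0)$ and $\Phi^{t_1}(q_1)$ tend to $(\bar h-\bar R)e_3$ and $(\bar h+\bar R)e_3$. Both points lie on the unit sphere, whence $\bar R=1$ and $\bar h=0$. This contradicts the choice of $t_1$. Thus for small $\ka$ the solution stays in $\calU_{\ka_1}$, and \eqref{length} holds with $t^+$ in place of $t_1$.

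\emph{Step 2: $t^+$ is finite.} Let $\ka_1$ be so small that Theorem \ref{key} holds on $\calU_{\ka_1}$ with $\eta=\vartheta/(2C_1)$. The function $G$ is locally bounded, and it is continuous off the axis. Hence
$$I(\Gamma(t))-I(\Gamma_0)=\int_0^t\int_{\Gamma(s)}GV\;ds.$$
At times when $\|V\|\le\ka_1$, the inner integral is bounded by $\eta\|V\|$, by \eqref{keyb}. At all other times it is bounded by $C\|V\|\le C\|V\|^2/\ka_1$. So \eqref{length} gives
$$|I(\Gamma(t))-I(\Gamma_0)|\le\frac\vartheta2\sqrt{e_0}+\frac{2C}{\ka_1}e_0\le\vartheta\sqrt{e_0}$$
if $\ka$ is small. By \eqref{crit}, $I(\Gamma(t))$ stays below a negative constant.

If $t^+=\infty$, then by \eqref{length} there are times $t_j$ with $\|V(t_j)\|\to0$. Now \eqref{keyc} yields $\liminf_jI(\Gamma(t_j))\ge0$, a contradiction.

\emph{Step 3: $\la(t)\to0$.} By \eqref{sigma} we have $\sigma\ge c\la$ and $|\nabla(1/\sigma)|\le C/\la$ on $\Sp^3\setminus\{p_\la\}$. The transformation law for the second fundamental form therefore gives
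$$|A_{\Gamma(t)}|\le C\sigma^{-1}|A_{S(t)}|+C/\la(t).$$
Let $B\subset\R^3$ be a ball of radius $\theta\la(t)$. Its preimage $B'$ under $\Phi^t$ has diameter at most $C\theta$. Using (K2), we find
$$\int_{\Gamma(t)\cap B}|A|^2\le C\int_{S(t)\cap B'}|A|^2+C\theta^2.$$
By Lemma \ref{flat} this is at most $\ep_0$, if $\theta$ and $\ka_1$ are small. Now (K4) yields $t^+-t\ge c\la(t)^4$.

\emph{Step 4: the shape of the handles.} Put $\ell=R\sin\la$ and $z=(h+R\cos\la)e_3$, so that
\begin{equation}\label{rescale}
\frac{\Gamma(t)-z(t)}{\ell(t)}=\pi_{\la(t)}(S(t)).
\end{equation}
Let $t_j\to t^+$, and consider the solutions
$$\hat\Gamma_j(\tau)=\ell(t_j)^{-1}\big(\Gamma(t_j+\ell(t_j)^4\tau)-z(t_j)\big).$$
By Step 3 and (K4) they exist on a fixed interval $[0,\tau_0]$, with uniform bounds for all derivatives of the curvature on $[\tau_0/2,\tau_0]$. Since $e(t)$ converges as $t\to t^+$, their loss of energy on $[0,\tau_0]$ tends to zero. Choose $\tau_j\in[\tau_0/2,\tau_0]$ at which the $L_2$-norm of the velocity tends to zero.

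By (K2) and the compactness theorem \cite[Theorem 4.2]{KS01}, a subsequence of $\hat\Gamma_j(\tau_j)$ converges, smoothly on compact sets, to a properly immersed surface $\hat\Gamma$ with $E_{\hat\Gamma}=0$. The computation leading to \eqref{move}, with compactly supported $\vp$, shows that the area measures of $\hat\Gamma_j(0)$ have the same limit. By \eqref{rescale} and (K2), the area measures of $S(t_j)$ thus converge to that of $N=\pi_0^{-1}(\hat\Gamma)$. This surface is properly immersed in $\Sp^3\setminus\{q_0\}$, and $E_N=0$.

The surface $N$ is symmetric, contains $q_1$ and $q_2$, and satisfies $d(N,\Sigma)\le\ka_1$. It inherits \eqref{flateq}, the first inequality by lower semicontinuity. Hence (K3) gives $r|A|\le C$ on $N$. By Lemma \ref{graph}, $N$ is the graph of a function $v$ on $\Sigma\setminus\{q_0\}$ whose $C^1$-norm is as small as we wish, if $\ka_1$ is small. By \eqref{flateq} and $|v|_2\le C(1+|A|)$, we have $v\in\calX$.

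Let $\zeta_s$ be a standard cut-off function of $r$, equal to $0$ for $r\le s$ and to $1$ for $r\ge2s$. By \eqref{H3}, $\zeta_sv\to v$ in $H^2$ as $s\to0$. Also $\|\zeta_sv\|_{C^1}\le C\|v\|_{C^1}$, because $v(q_0)=0$. Since $\W'(v)(\zeta_sv)=0$, inequality \eqref{rem} gives in the limit
$$B(v,v)\le C\|v\|_{C^1}\|v\|_{H^2}^2.$$
By coercivity, $v=0$. As the sequence $t_j$ was arbitrary, $d(S(t),\Sigma)\to0$.
\end{proof}

It remains to find initial values which satisfy \eqref{crit}.

\begin{cor}\label{data}
Assume {\rm(H1)--(H3)}. For each $\ka_1>0$ there is a surface $\Gamma_0$ for which the conclusions of Theorem \ref{collapse} hold. They also hold for every symmetric surface sufficiently close to $\Gamma_0$ in $C^2$.
\end{cor}

\begin{proof}
Fix a radial function $\zeta\in C_c^\infty(\R^2)$ with $\zeta\ge0$ and $\zeta\not\equiv0$. For small $a>0$ put $\la=a^2$ and
$$v(x)=-a\la\,(\zeta\psi)\big(x_1/\la,\,x_2/\la\big)$$
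on $\Sigma$ near $q_0$, and let $v=0$ elsewhere. Then $v\in\calX$ and $\|v\|_{C^1}+\|v\|_{H^2}\le Ca$. By \eqref{coerc}, the surface $\Gamma_0=\Phi_\la(\Sigma_v)$ lies in $\calU_{Ca}$ and satisfies $e(\Gamma_0)\le Ca^2$. The computations \eqref{Ieq} and \eqref{Idiff} apply to it, and together with \eqref{limit} they give
$$I(\Gamma_0)=O(a^2)-a\Big(16\int_{\R^2}\frac{\zeta(y)\psi(y)^2}{(1+|y|^2)^4}\,dy+o(1)\Big)\quad\text{as }a\to0.$$
Hence \eqref{crit} holds for all small $a$, with some $\vartheta>0$ independent of $a$. Take $\ka$ from Theorem \ref{collapse} for this $\vartheta$, and then choose $a$ so small that $\Gamma_0\in\calU_{\ka/2}$.

A symmetric surface which is $C^2$-close to $\Gamma_0$ meets the axis near the three points $\Phi_\la(q_i)$. Normalizing it by an element of $\calM$ as above, we see that it lies in $\calU_\ka$. By continuity it satisfies \eqref{crit} as well.
\end{proof}

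\section{Applications}\label{sec:appl}

The form $B$ acts on an eigenfunction of $J$ with eigenvalue $\mu$ by the factor $\frac12\mu(\mu+2)$. So (H3) is a statement about symmetric eigenfunctions. None of them may have an eigenvalue in $(-2,0)$, and those with eigenvalue $-2$ or $0$ must span a space whose elements are determined by their values at $q_0,q_1,q_2$.

\subsection{Tori}

The Clifford torus $\xi_{1,1}=\{x\in\Sp^3:x_1^2-x_2^2=2x_3x_4\}$ is parametrized by
$$\sqrt2\,x_1=\sin\alpha,\quad\sqrt2\,x_2=\sin\beta,\quad x_4-x_3=\cos\alpha,\quad x_4+x_3=\cos\beta.$$
It has area $2\pi^2$ and no umbilics. It meets $\calC$ orthogonally at $(\alpha,\beta)=(0,0)$, $(\pi,0)$ and $(0,\pi)$. The symmetric eigenfunctions of $J=-2\partial_\alpha^2-2\partial_\beta^2-4$ are $\cos k\alpha\cos l\beta$, with eigenvalues $2(k^2+l^2)-4$. No eigenvalue lies in $(-2,0)$. The eigenvalues $-2$ and $0$ belong to $\cos\alpha$, $\cos\beta$ and $\cos\alpha\cos\beta$. The values of these functions at the three points form the linearly independent vectors $(1,-1,1)$, $(1,1,-1)$ and $(1,-1,-1)$. Thus (H1)--(H3) hold.

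\subsection{Surfaces of higher genus}

Let $g\ge2$ and $m=g+1$, and use the coordinates $z=x_1+ix_2$, $w=x_4+ix_3$. The points
$$P_k=(e^{i\pi(2k+1)/4},0),\quad k\in\mathbb Z_4,\qquad Q_j=(0,e^{i\pi j/m}),\quad j\in\mathbb Z_{2m},$$
are the vertices of a tiling of $\Sp^3$ by the tetrahedra $P_kP_{k+1}Q_jQ_{j+1}$. The Lawson surface $\Sigma=\xi_{g,1}$ is the union of the minimal discs which span the geodesic quadrilaterals $P_kQ_jP_{k+1}Q_{j+1}$ with $j+k$ even. We need the following known properties.

\begin{itemize}
\item[(L1)] $\Sigma$ is an embedded minimal surface of genus $g$. It meets $\calC$ exactly in the points $Q_j$, and does so orthogonally. Its only umbilics are the points $P_k$ \cite{Law}. Its area is less than $8\pi$ \cite{Kus}.

\item[(L2)] $\Sigma$ is symmetric. It is also invariant under the $m$ reflections of the $w$-plane in the lines $\arg w=(j+\frac12)\pi/m$, and under the map $\Theta(x_1,x_2,w)=(x_2,x_1,e^{i\pi/m}w)$; see \cite{Law,KW}.

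\item[(L3)] $J$ has exactly $2g+3=2m+1$ negative eigenvalues, counted with multiplicity. Its kernel consists of the normal components of Killing fields. This is the theorem of Kapouleas and Wiygul \cite{KW}.
\end{itemize}

With $q_i=Q_i$, (L1) gives (H1) and (H2). To our recollection, the Willmore stability of the Lawson surfaces has been announced by Kusner and Wang. We deduce the symmetric version (H3) from (L1)--(L3).

We use Courant's argument in the following form. Suppose that $u$ is a symmetric eigenfunction with eigenvalue $\mu$. Suppose also that there are $N$ disjoint symmetric open sets, on each of which $u$ is nontrivial and has zero boundary values. Then at least $N-1$ eigenvalues with symmetric eigenfunctions lie strictly below $\mu$. Otherwise a nontrivial combination of $N-1$ of the restrictions of $u$ would be orthogonal to all lower eigenfunctions. It would then be an eigenfunction which vanishes on an open set, and this is impossible.

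Let $K$ be the normal component of the rotation field of the $w$-plane. It is symmetric, $JK=0$, and $K(Q_j)=\pm1$. It is odd under the $m$ reflections in (L2), whose mirrors cut $\Sp^3$ into $2m$ wedges, each containing one point $Q_j$. So there are at least $2m-1$ negative eigenvalues with symmetric eigenfunctions. The function $n_1$ is odd in $x_1$ and even in $x_2$, and $n_2$ has the opposite parities. These two functions supply two further negative eigenvalues. By (L3) there are no others, so
\begin{itemize}
\item[(a)] $J$ has exactly $2m-1$ negative eigenvalues on symmetric functions;
\item[(b)] $J\ge0$ on functions which are odd in both $x_1$ and $x_2$.
\end{itemize}

Let $D=\Sigma\cap\{x_1>0,\,x_2>0\}$. Its closure is the quotient of $\Sigma$ by the two reflections, so it is a connected surface with $2m$ corners. Counting cells gives $2-2g=4\chi(\bar D)-2m$. Hence $\chi(\bar D)=1$, and $D$ is a disc.

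The point $P_0\in D$ is fixed by $\Theta$. The tangent plane there is the $w$-plane, and $\Theta$ reverses the normal. Therefore $u=n_4+in_3$ satisfies $u\circ\Theta=-e^{i\pi/m}u$. In the Taylor series of $u$ at $P_0$, only monomials $w^k\bar w^l$ with $k-l\equiv m+1$ modulo $2m$ can occur. So the symmetric eigenfunction $n_4$ vanishes at $P_0$ to order at least $m-1$. Its nodal set divides a neighbourhood of $P_0$ into at least $2m-2$ sectors of alternating sign.

These sectors belong to different components of $D\setminus\{n_4=0\}$. If two of them belonged to the same component, there would be a Jordan curve in $D$ through $P_0$ on which $n_4$ has one sign, apart from $P_0$, and which encloses a sector of the opposite sign. It would then enclose a whole nodal domain, relatively compact in $D$. Restricting $n_4$ to this domain and extending it oddly in $x_1$ and $x_2$, we would obtain a function with Rayleigh quotient $-2$, contrary to (b).

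Courant's argument now gives at least $2m-3$ eigenvalues below $-2$ with symmetric eigenfunctions. The functions $n_3$ and $n_4$ are linearly independent, as their values at $Q_0$ and $Q_1$ show. By (a), they span the symmetric eigenspace for $-2$, and no symmetric eigenfunction has its eigenvalue in $(-2,0)$. Averaging a Killing field over the two reflections leaves a multiple of the rotation of the $w$-plane. So by (L3) the symmetric kernel of $J$ is spanned by $K$.

Finally, at a point $Q_j=(0,e^{i\phi})$ the normal is $\pm(0,ie^{i\phi})$. A combination of $n_3$, $n_4$ and $K$ therefore takes the value $\pm(c_1\cos\phi-c_2\sin\phi+c_3)$ there. This expression vanishes at three distinct points of the circle only if $c_1=c_2=c_3=0$. Thus (H3) holds.

\medskip

Corollary \ref{data} is now available for every $g\ge1$. We choose $\ka_1$ small, recall that the surfaces in $\calU_{\ka_1}$ lie close to the unit sphere, and pass to the limit in \eqref{rescale}, using (K2) for the Hausdorff convergence. This proves our main result.

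\begin{thm}\label{main}
Let $g\ge1$ and $\delta>0$. There is a smooth closed embedded surface $\Gamma_0\subset\R^3$ of genus $g$, invariant under the reflections in two orthogonal planes, with
$$\W(\Gamma_0)<\min\{|\xi_{g,1}|+\delta,\;8\pi\},$$
whose Willmore flow has a finite maximal time of existence $t^+$. In particular, for $g=1$ we have $\W(\Gamma_0)<2\pi^2+\delta$.

The surfaces $\Gamma(t)$ are embedded, have diameter at least $1$, and lie in the $\delta$-neighbourhood of the unit sphere. There are points $z(t)$ and scales $\ell(t)\to0$ such that, as $t\to t^+$,
$$\frac{\Gamma(t)-z(t)}{\ell(t)}\longrightarrow\pi_0\big(\xi_{g,1}\setminus\{q_0\}\big)$$
in the sense of Radon measures and locally in Hausdorff distance. The limit is the stereographic image of $\xi_{g,1}$ from one of its own points, a complete embedded Willmore surface of genus $g$ with one end.

The same assertions hold for every surface with the same two symmetries which is sufficiently close to $\Gamma_0$ in $C^2$.
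\end{thm}

\begin{rem}
By \cite{MN}, tori with energy exactly $2\pi^2$ are stationary. Theorem \ref{main} shows that no larger energy bound implies global existence for tori. For $g\ge2$ the same conclusion holds if $\xi_{g,1}$ is a minimizer, as conjectured in \cite{Kus}. The failure of the $8\pi$-theorem does not depend on this conjecture. There is no conflict with the local convergence theorem of \cite{CFS}, since the neighbourhood provided there shrinks as the minimizer degenerates along its M\"obius orbit.
\end{rem}

\begin{rem}
The symmetry is used in an essential way, and we do not claim that the singularity persists under perturbations which break it. We also do not determine the rate at which $\ell(t)$ tends to zero.
\end{rem}

\end{document}
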